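\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{abs}[equation]{}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Curv}{\operatorname{Curv}}
\newcommand{\Ric}{\operatorname{Ric}}
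\newcommand{\GM}{\nabla^{\mathrm{GM}}}
\newcommand{\claim}[2]{\par\medskip\noindent{\bf Claim #1:} {\em #2}\par\medskip}
\renewcommand{\labelenumi}{\arabic{enumi}.)}

\title{On singular and open varieties with holomorphic projective connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Projective space, complex tori and compact quotients of the ball $\BB^n$ carry holomorphic projective connections. Kobayashi and Ochiai \cite{KO} showed that, up to \'etale covers, there are no other examples among compact K\"ahler--Einstein manifolds or compact K\"ahler surfaces. In {\em On manifolds with holomorphic normal projective connections} \cite{JR1}, Jahnke and Radloff proved that exactly one class has to be added for projective threefolds: the modular families of false elliptic curves. In \cite{JR2} they extended the classification to projective manifolds of any dimension, assuming that the connection is flat.

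These results concern varieties which are both smooth and compact. In this article we allow singularities and a boundary, in every dimension and without a flatness assumption. A {\em pair} $(X,D)$ will consist of a normal complex projective variety $X$ of dimension $n\ge2$ and a reduced divisor $D$, possibly zero, such that $(X,D)$ is log canonical and $X$ is of klt type. This includes klt varieties, manifolds with a normal crossing divisor, and reduced dlt pairs. A holomorphic projective connection on $(X,D)$ is defined in the classical way, with $T_X(-\log D)$ in place of $T_X$. It only has to be given outside a subset of codimension two (see \ref{def}).

\medskip
\noindent{\bf Theorem \ref{main}} {\em A pair $(X,D)$ admits a holomorphic projective connection if and only if $X\setminus D$ has a finite cover, \'etale in codimension one, which is
\begin{enumerate}
\item $\PP_n$,
\item a principal $(\C^*)^k$--bundle over an abelian variety, $0\le k\le n$,
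\item a Kuga family of abelian varieties over a Shimura curve or a modular curve, or
\item a smooth quotient of $\BB^n$ of finite volume,
\end{enumerate}
and, in the last three cases, $K_X+D$ is nef. Each of these pairs admits a flat holomorphic projective connection.}
\medskip

\noindent Kuga families are defined in Example~\ref{models}. For $D=0$ the theorem says that a projective klt variety with a holomorphic projective connection on its smooth locus is a finite quotient of $\PP_n$, of an abelian variety, of a compact Kuga family or of a compact ball quotient. In particular, it has only quotient singularities. The main theorem of \cite{JR1} is the case of smooth threefolds. With a boundary the list grows. It contains quotients of $\C^n$ by non--abelian nilpotent groups, and examples of logarithmic Kodaira dimension one in every dimension, beginning with the elliptic modular surfaces.

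Biswas and Dumitrescu \cite{BD} proved that on a smooth projective threefold which is not covered by a torus every holomorphic projective connection is flat. They conjectured the same for compact K\"ahler manifolds with $c_1\ne0$. The analogue for pairs is true:

\medskip
\noindent{\bf Theorem \ref{flat}} {\em If $K_X+D\not\equiv0$, then every holomorphic projective connection on $(X,D)$ is flat.}
\medskip

\noindent The proof of Theorem~\ref{main} has two main new ingredients. First, $K_X+D$ is numerically trivial on $D$ (Lemma~\ref{boundary}), which keeps the minimal model program away from the boundary. Second, the periods of the fibres of the Iitaka fibration are Killing fields, and Killing fields extend across degenerate fibres. This leads to a holomorphic connection on a twist of the Hodge bundle, with no assumption on the base or on the singular fibres (section~\ref{sec ab}). In the compact smooth case that connection was already the key point of \cite{JR1,JR2}, where it is obtained differently.

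For $n\ge4$ we use the recent theorem on the existence of good minimal models, which is at present available in the preprints \cite{OA,HJL}; see \ref{notation}. Theorem~\ref{main} is false for arbitrary log canonical $X$ (Remark~\ref{lc}), and we do not determine the list in that generality.

Section~\ref{sec def} contains the examples and the local theory. Mori fibre spaces are treated in section~\ref{sec mfs}, minimal pairs in sections~\ref{sec min} and \ref{sec ab}. The two theorems are proved in section~\ref{sec main}.

\section{Projective connections on pairs}\label{sec def}

Throughout, $(X,D)$ is a pair in the above sense. We write
\[
K=K_X+D,\qquad L=\tfrac1{n+1}K,\qquad \cT=T_X(-\log D),
\]
and $X^\circ$ for the locus where $X$ and $D$ are smooth. An open subset is {\em big} if its complement is analytic of codimension at least two.

\begin{abs}\label{def}
{\bf Holomorphic projective connections.} Two torsion free connections are {\em projectively equivalent} if
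\begin{equation}\label{change}
\nabla'_uv=\nabla_uv+\varphi(u)v+\varphi(v)u
\end{equation}
for a $1$--form $\varphi$. A {\em holomorphic projective connection} on $(X,D)$ is given by an open cover of a big open subset of $X^\circ$ and, on each member of the cover, a torsion free holomorphic connection $\cT\to\Omega^1_X\otimes\cT$. These connections have to be projectively equivalent on overlaps, away from $D$. We call the projective connection {\em flat} if, away from $D$, it is locally that of $\PP_n$. For $X$ smooth and $D=0$ this is the normal projective connection of \cite{KO,JR1}.
\end{abs}

\begin{example}\label{models}
Besides $\PP_n$ (type 1), the following quasi--projective manifolds $M$ are quotients of domains in $\C^n\subset\PP_n$ by projective transformations. Hence they have a flat projective connection and contain no complete rational curve.

{\em Type 2: principal $(\C^*)^k$--bundles over abelian varieties.} By the Appell--Humbert theorem, $M$ is the quotient of $\C^{n-k}\times\C^k$ by affine maps
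\begin{equation}\label{AH}
(z,w)\mapsto(z+\lambda,\ w+H(z,\lambda)+c),
\end{equation}
where $H$ is linear in $z$ and antilinear in $\lambda$. A connected finite \'etale cover of $M$ is again of type 2.

{\em Type 3: Kuga families.} By this we mean an abelian scheme $M\to C$ of relative dimension $g=n-1$ over a smooth curve $C=\bar C\setminus\Sigma$, with unipotent monodromy around $\Sigma$, whose extended Hodge bundle $E^{1,0}$ attains the Arakelov bound:
\begin{equation}\label{arakelov}
2\deg E^{1,0}=g\deg(K_{\bar C}+\Sigma)>0.
\end{equation}
These families were determined by Viehweg and Zuo \cite{VZ}. The variation of Hodge structures is the tensor product of a unitary local system with the uniformizing variation of rank two. Thus $M$ is the quotient of $\HH\times\C^g$ by maps
\[
(\tau,z)\mapsto\Big(\frac{a\tau+b}{c\tau+d},\ \frac{uz+\lambda\tau+\mu}{c\tau+d}\Big),\qquad u\in{\rm U}(g),
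\]
and the periods span the space of all functions $\lambda\tau+\mu$ with $\lambda,\mu\in\C^g$. Up to \'etale base change and isogeny, $M$ is a family over a compact quaternionic Shimura curve if $\Sigma=\emptyset$, and the $g$--th fibre power of a modular family of elliptic curves otherwise.

{\em Type 4: smooth ball quotients of finite volume.} We realize $\BB^n$ as the domain
\begin{equation}\label{siegel}
b(z,w):={\rm Im}\,w-|z|^2>0,\qquad (z,w)\in\C^{n-1}\times\C.
\end{equation}
The algebraic structure of such a quotient is unique (see the appendix of \cite{De}).

A {\em good compactification} of $M$ is a projective simple normal crossing pair $(\bar M,\partial)$ with $M=\bar M\setminus\partial$ and $K_{\bar M}+\partial$ nef, such that near {\em every} point of $\bar M$ the flat structure is given by a holomorphic connection on $T_{\bar M}(-\log\partial)$. In type 2, any associated bundle of smooth projective toric varieties is one. In types 3 and 4, after a finite \'etale cover, a smooth toroidal compactification is one (\cite{FC}, Chapter~VI; \cite{Mok}). Indeed, in all three cases the boundary has local equations which are exponentials of linear functions of the above coordinates, so the logarithmic frame is parallel. In type 4, $\partial$ consists of one abelian variety for each cusp.
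\end{example}

\begin{abs}\label{norm}
{\bf Normalized connections and residues.} Fix a holomorphic projective connection on $(X,D)$ and a local generator $\sigma$ of a Cartier multiple $mK$. The change \eqref{change} adds $(n+1)\varphi$ to the connection form of $\det\cT$. Hence the projective class contains a unique connection $\nabla^\sigma$ for which $\sigma$ is parallel. For a unit $h$, the connections $\nabla^{h\sigma}$ and $\nabla^\sigma$ are related by \eqref{change} with
\begin{equation}\label{sigma}
\varphi=\frac{dh}{m(n+1)h}.
\end{equation}
Let $x=0$ be a local equation of $D$ in $X^\circ$ and $\xi=x\,\partial/\partial x$. As a section of $\cT|_D$, the field $\xi$ is canonical and nowhere zero. Since $\nabla^\sigma$ arises from a holomorphic connection by a change with holomorphic $\varphi$, it is a logarithmic connection on $\cT$ with residue
\begin{equation}\label{res}
R(v)=\varphi_\sigma(v)\,\xi,\qquad \varphi_\sigma\in\Omega^1_D.
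\end{equation}
In particular $R\xi=0$. Conversely, a torsion free logarithmic connection with such a residue is equivalent to a holomorphic one. So, by Hartogs' theorem, a holomorphic projective connection extends to all of $X^\circ$. These connections form an affine space. They pull back under finite covers branched in codimension one only along $D$, and invariant ones descend under such Galois covers.

Let $\Gamma_j$ be the matrices of $\nabla^\sigma$ in the frame $e_1=\xi$, $e_j=\partial/\partial x_j$. Along $D$ we have $\Gamma_1=R$ and $\Gamma_j\xi=Re_j$, and the curvature is $\Curv(\xi,e_j)=-e_j(R)+[R,\Gamma_j]$. Therefore, along $D$,
\begin{equation}\label{curv}
\Curv(\xi,v)\ \text{ annihilates $\xi$ and has image in }\cO_D\,\xi.
\end{equation}
It follows that $\Ric(\xi,v)=\tr(u\mapsto\Curv(u,\xi)v)$ vanishes on $D$.
\end{abs}

\begin{abs}\label{V}
{\bf The bundle $V$.} (\cite{BEG}). For each $\sigma$ consider $\cO\oplus\cT$ with the connection
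\[
\nabla_u(s,v)=\big(u(s)-\tfrac1{n-1}\Ric(u,v),\ \nabla^\sigma_uv+su\big).
\]
These connections correspond to each other under $(s,v)\mapsto h^{-1/m(n+1)}(s-\varphi(v),v)$, with $\varphi$ as in \eqref{sigma}. We obtain on $X^\circ$ an extension
\begin{equation}\label{ext}
0\longrightarrow L\longrightarrow V\longrightarrow\cT\otimes L\longrightarrow0
\end{equation}
and a logarithmic connection on $V$. Here $V$ is the formal twist by $L$ of the {\em canonical extension} of $\cT$ by $\cO$, whose class is $c_1(K)$ up to a non--zero factor. The roots of unity involved affect neither connections nor slopes nor rational Chern classes. By \ref{norm} the residue is $(s,v)\mapsto(0,(s+\varphi_\sigma(v))\xi)$, which is nilpotent.
\end{abs}

\begin{lemma}\label{parallel}
The parallel sections of a holomorphic connection on a connected manifold form a local system, whether or not the connection is flat.
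\end{lemma}

\begin{proof}
Extend a parallel germ at any point of a coordinate ball by transport along the rays through that point. The resulting section is holomorphic, and it is parallel by the identity theorem.
\end{proof}

\begin{lemma}\label{ram}
Let $h_i:W\to M_i$, $i=1,2$, be generically \'etale maps of complex manifolds. Suppose that $M_1$ and $M_2$ carry holomorphic projective connections whose pull--backs agree where both maps are \'etale. Then $h_1$ and $h_2$ have the same ramification divisor.
\end{lemma}

\begin{proof}
We may assume that $W$ is a ball and that $M_i$ has a volume form $\sigma_i$. Write $h_1^*\sigma_1=j\cdot h_2^*\sigma_2$. Near a general point there is a parallel isomorphism $h_1^*V_1\to h_2^*V_2$ sending $(1,0)$ to $(j^{1/(n+1)},0)$. By Lemma~\ref{parallel}, it extends to $W$ together with its inverse. So $j$ is a unit.
\end{proof}

\begin{abs}\label{charts}
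{\bf Codimension two.} Assume that $X$ is klt. Outside a subset of codimension three, $X$ is locally the quotient of a manifold by a finite group acting freely in codimension one (\cite{GKKP}, section~9). Since $(X,D)$ is log canonical, we may assume that $D$ has normal crossings in these {\em charts}. The bundles $\cT$ and $V$ extend to the charts, and so do their logarithmic connections, by Hartogs' theorem. A general complete intersection surface $S\subset X$ lies in this part of $X$, and we compute Chern classes on $S$ as an orbifold.

Let $\cF$ be a bundle on $S$, possibly twisted by $L$, which has a logarithmic connection with nilpotent residues $R_i$ along the normalized boundary curves $S_i$. Then
\begin{equation}\label{chern}
\ch_1(\cF)=0,\qquad \ch_2(\cF)=0.
\end{equation}
To see this, compare the connection with a Chern connection and apply Stokes' formula (cf.\ \cite{EV}, Appendix~B). If $a$ denotes the normalized Atiyah class, this gives
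\[
\ch_1(\cF)=-\sum_i\tr(R_i)[S_i],\qquad 2\ch_2(\cF)=-\sum_i\int_{S_i}\tr\big(R_i\circ a(\cF|_{S_i})\big).
\]
On the curve $S_i$, the endomorphism $R_i$ is strictly triangular for a flag of subbundles. The Atiyah class has a representative preserving that flag, so all terms vanish. In particular, \eqref{chern} holds for $V$. This means
\begin{equation}\label{MY}
2(n+1)\,c_2(\cT)\cdot S=n\,K^2\cdot S.
\end{equation}
\end{abs}

\begin{lemma}\label{boundary}
If $X$ is klt and $(X,D)$ has a holomorphic projective connection, then $K\cdot C=0$ for every curve $C\subset D$.
\end{lemma}

\begin{proof}
Let $E$ be the normalization of a component of $D$. By \eqref{sigma} and \eqref{res}, the rule $\sigma\mapsto m(n+1)\varphi_\sigma\otimes\sigma$ defines a holomorphic connection on $mK$ over $E\cap X^\circ$. On a branch of $D$ in a chart, $\varphi_\sigma$ extends with at most a logarithmic pole along a second branch. Where two branches cross, torsion freeness gives $R_1\xi_2=R_2\xi_1$, that is,
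\[
\varphi_{\sigma,1}(\xi_2)\,\xi_1=\varphi_{\sigma,2}(\xi_1)\,\xi_2.
\]
Both coefficients vanish, so there is no pole. Thus $mK$ has a holomorphic connection on a big open subset of $E$. Its degree on every general complete intersection curve of ample divisors of $E$ is zero, and hence $K|_E\equiv0$ by the Hodge index theorem.
\end{proof}

\begin{abs}\label{notation}
{\bf Conventions and results from Mori theory.} A {\em quasi--\'etale cover} is a finite surjective morphism of normal varieties which is \'etale in codimension one. Such a cover of a klt variety is klt. A variety $X$ is of {\em klt type} if $(X,\Delta)$ is klt for some $\Delta\ge0$; it is then klt wherever $K_X$ is $\Q$--Cartier. We use two facts.

(a) If $(X,D)$ is a pair with $X$ $\Q$--factorial, then a finite sequence of $K$--negative divisorial contractions and flips leads to a Mori fibre space or to a model on which $K$ is semiample. This is classical for $n\le3$. In general it follows from the existence of good minimal models (\cite{OA}, Theorem~11.1; \cite{HJL}, Theorem~1.1), together with \cite{BCHM} and \cite{Bi}, Theorem~1.9.

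(b) The fibres of a resolution of a klt variety $W$ are rationally chain connected \cite{HM}. Hence a rational map from $W$ to a variety without complete rational curves is a morphism, provided its graph is proper over $W$.
\end{abs}

\section{Mori fibre spaces}\label{sec mfs}

\begin{theorem}\label{mfs}
Let $(X,D)$ be a $\Q$--factorial pair with a holomorphic projective connection, and let $f:X\to Z$ be a Mori fibre space for $K$. Then $D=0$, and $\PP_n$ is a quasi--\'etale cover of $X$.
\end{theorem}

\begin{proof}
Let $F$ be a general fibre, with an ample polarization. Then
\[
\mu_{\max}(\Omega^1_F(\log D))\le0.
\]
If $F$ is a curve, this follows from $K\cdot F<0$. Otherwise $D\cap F=\emptyset$ by Lemma~\ref{boundary}, so $F$ is a klt Fano variety, and its tangent sheaf is generically nef (\cite{Ou}, applied to a small $\Q$--factorialization).

Let $W\subset V|_F$ be the maximal destabilizing subsheaf. The second fundamental form $W\to(V|_F/W)\otimes\Omega^1_F(\log D)$ vanishes, because the maximal slope of the target is less than $\mu(W)$. So $W$ inherits a logarithmic connection with nilpotent residues and has degree zero. Hence $V|_F$ is semistable of degree zero.

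If $\dim Z>0$, then \eqref{ext} and $df$ give a quotient $L|_F^{\oplus\dim Z}$ of $V|_F$ of negative degree, which is impossible. Thus $X=F$ is Fano, $D=0$, and the canonical extension is semistable. By \cite{GKP}, Theorem~1.3, a projective klt variety with $-K_X$ nef, with semistable canonical extension and satisfying \eqref{MY} is a quasi--\'etale quotient of $\PP_n$ or of an abelian variety. Since $-K_X$ is ample, it is the former.
\end{proof}

\section{Minimal pairs}\label{sec min}

\begin{theorem}\label{min}
Let $(X,D)$ be a $\Q$--factorial pair with a holomorphic projective connection, and let $K$ be semiample. Then $\kappa(K)$ is $0$, $1$ or $n$. Accordingly, $X\setminus D$ has a quasi--\'etale cover of type 2, 3 or 4.
\end{theorem}

The theorem is the union of Propositions~\ref{zero}, \ref{big} and \ref{inter}, in which we keep its hypotheses.

\begin{proposition}\label{zero}
If $K\equiv0$, then $X\setminus D$ has a quasi--\'etale cover of type 2.
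\end{proposition}

\begin{proof}
The dual of $\cT$ is generically semipositive (\cite{CP}, Theorem~2.1) and has degree zero, so $\cT$ is semistable. By \eqref{MY}, $\ch_2(\cT)\cdot S=0$. A semistable reflexive sheaf on a projective klt variety with these vanishing Chern numbers becomes locally free and flat on a quasi--\'etale cover (\cite{LT}, Theorem~1.4). We pass to this cover.

Let $\pi:\tilde X\to X$ be a functorial log resolution, and let $\tilde D$ be the reduced sum of the preimage of $D$ and the exceptional divisors $E_i$. Logarithmic vector fields lift (\cite{GKK}, Corollary~4.7), which gives a map $\pi^*\cT\to T_{\tilde X}(-\log\tilde D)$. Its determinant has divisor $-\sum a_iE_i$, where the $a_i\ge0$ are the log discrepancies. So all $a_i$ vanish, and the map is an isomorphism. Since $X\setminus D$ is klt, no $E_i$ lies over it. Hence $X\setminus D=\tilde X\setminus\tilde D$.

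Now $(\tilde X,\tilde D)$ is log smooth with $c_1=c_2=0$. By a theorem of Druel and Lo Bianco, such a pair is a bundle of toric pairs over an \'etale quotient of an abelian variety (\cite{DL}, Corollary~1.7; \cite{Iw}, Corollary~1.6). The automorphism group of a complete toric pair is a finite extension of its torus. A finite \'etale base change therefore turns $X\setminus D$ into a principal torus bundle over an abelian variety.
\end{proof}

In the case of general type we follow Simpson's approach to uniformization \cite{Si1}, with a reduction to surfaces as in \cite{GKPT}. For related results with a boundary see \cite{De,Ca}. The main issue is completeness at the singular points of $X$ lying on $D$.

\begin{proposition}\label{big}
If $K$ is big, then $X\setminus D$ has a quasi--\'etale cover of type 4.
\end{proposition}

\begin{proof}
Call an element of ${\rm PU}(1,n)$ a {\em vertical translation} if it is unipotent with logarithm of rank one. In suitable coordinates \eqref{siegel} it is $(z,w)\mapsto(z,w\pm1)$.

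\claim{1}{There are a representation $\rho:\pi_1(X^\circ\setminus D)\to{\rm PU}(1,n)$ and an equivariant local biholomorphism $\Phi$ from the universal cover of $X^\circ\setminus D$ to $\BB^n$. The meridians of $D$ are mapped to vertical translations, and $D$ is smooth in the charts of \ref{charts}.}

\noindent{\em Proof of Claim 1.} By \cite{GT}, Theorem~C, $\cT$ is semistable with respect to the nef and big divisor $K$. So
\[
\mu_{\max}(\cT\otimes L)=\big(\tfrac1{n+1}-\tfrac1n\big)K^n<0.
\]
The strict inequality persists for an ample class close to $K$. Let $H$ be a high multiple of that class, and let $C=H_1\cap\dots\cap H_{n-1}$ with general $H_i\in|H|$. By the restriction theorem of Mehta and Ramanathan, all non--zero subsheaves of $(\cT\otimes L)|_C$ have negative degree.

Choose a general $B\in|mK|$, regard $L$ as the parabolic line bundle $\cO(B/m(n+1))$, and put $U=X^\circ\setminus(D\cup B)$. Consider the graded logarithmic Higgs bundle
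\[
\cG=L\oplus(\cT\otimes L),\qquad \theta={\rm id}:L\to(\cT\otimes L)\otimes\Omega^1_X(\log D).
\]
Its restriction to $C$ is stable of degree zero. Indeed, it suffices to test graded Higgs subbundles. Those contained in $\cT\otimes L$ have negative degree. The others contain $L\oplus(T_C(-\log D)\otimes L)$, so the quotient by one of them is a quotient of the ample bundle $N_{C/X}\otimes L$.

Let $S_i=\bigcap_{j\ne i}H_j$. Then $\cG|_{S_i}$ is stable as well, and it satisfies \eqref{chern} because $V$ does. It defines a parabolic Higgs bundle with vanishing characteristic numbers on a log resolution of $S_i$: pull it back to a sufficiently divisible root stack along $B$ and the exceptional curves, which maps to the orbifold $S_i$. This bundle is stable for the pull--back of $H$, hence for nearby ample classes. By Mochizuki's correspondence (\cite{Mo1}, Theorem~1.4) it has an adapted pluriharmonic metric, unique up to a factor. Being graded, it comes from a polarized complex variation of Hodge structures on $S_i\cap U$, with Hodge numbers $(1,n)$. On $C\cap U$ this is the irreducible variation attached to $\cG|_C$ by \cite{Si2}.

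By the Lefschetz theorem \cite{GM}, $\pi_1(S_i\cap U)=\pi_1(U)$, and $\pi_1(C\cap U)$ surjects onto this group. So the $S_i$ all define the same irreducible local system on $U$. It has a flat hermitian form $Q$ of signature $(1,n)$. It does not depend on the general curve $C$, since we may replace the $H_j$ one at a time.

This local system has a tame pure imaginary pluriharmonic metric $h$ (\cite{Mo2}, Theorem~25.28). By uniqueness, $h$ is a multiple of the Hodge metric on each general $C$. Normalize $h$ by $\det h=|\det Q|$. Then $Q^{-1}h$ is an involution on the general curves, hence everywhere. Its eigenline is holomorphic along these curves, whose tangent directions are dense, so it is holomorphic. The eigenline defines an equivariant map $\Phi$ to $\BB^n$, which restricts to the period maps of the $S_i$. Along $B$ the parabolic weight is scalar and $\theta$ has no pole. So the projective monodromy $\rho$ is trivial around $B$, and $\Phi$ extends across $B$.

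Each $S_i$ gives an isomorphism $\cT\to\Phi^*T_{\BB^n}$ over $C\setminus D$ which agrees with $d\Phi$ on $T_{S_i}$. These isomorphisms coincide, since the Higgs bundle $\cG|_C$ is simple. The $T_{S_i}$ span $T_X$ along $C$, so $d\Phi$ is invertible along $C\setminus D$. As $C$ is general, $\Phi$ has no ramification divisor.

At a point of $C\cap D$ the parabolic weight is zero, and the residue of $\theta$ is the nilpotent map $L\to\xi\otimes L$ of rank one. By \cite{Si2} the local monodromy is unipotent of the same Jordan type. Finally, suppose that two branches of $D$ cross in a chart. Then this happens on $S_1$. The two meridians give commuting vertical translations, which have the same fixed point and therefore proportional logarithms. By the nilpotent orbit theorem \cite{Sch}, these logarithms induce the two residues of $\theta$ at the crossing. But those residues have the distinct images $\xi_1\otimes L$ and $\xi_2\otimes L$. This proves Claim~1.

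\claim{2}{Let $W$ be a small conical neighbourhood of a point $y\in D$, and let $\gamma\in\pi:=\pi_1((W\cap X^\circ)\setminus D)$ be a meridian. Then $\rho(\gamma)$ is central in $\rho(\pi)$ and does not depend on the meridian.}

\noindent{\em Proof of Claim 2.} A finite quotient of $\pi$ defines a normal Galois cover $W'\to W$ with one point over $y$. Since $D$ is $\Q$--Cartier, its preimage $D'$ is the zero set of one function. By Grothendieck's connectedness theorem, $D'$ stays connected when a subset of dimension $\le n-3$ is removed. Outside such a subset $D'$ is locally irreducible: $D$ is smooth in the charts, so there $W'$ is locally dominated by a cyclic cover of a chart branched along a smooth divisor. Hence $D'$ is irreducible, and so is $D\cap W$. The whole Galois group stabilizes $D'$, so it centralizes the inertia group, which is generated by $\gamma$.

Thus $\gamma$ is central in every finite quotient of $\pi$. The finitely generated linear group $\rho(\pi)$ is residually finite, and all meridians are conjugate. This proves Claim~2.

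\medskip
Choose coordinates \eqref{siegel} adapted to $\rho(\gamma)$. The distance by which $\rho(\gamma)$ moves a point is a strictly decreasing function of $b$, with limit $0$ at infinity. By Claim~2, $b\circ\Phi$ is therefore single valued, and these functions glue near $D$ to a function $\beta$ on the smooth locus of the complement of $D$. Near a point of $D\cap X^\circ$, the Schwarz lemma shows that small meridians have length tending to zero, so $\beta\to\infty$ there. The function $-\beta$ is negative and plurisubharmonic, so it extends to a plurisubharmonic function on the normal space $W$. The extension equals $-\infty$ on a dense open subset of $D\cap W$, hence on all of it. By upper semicontinuity,
\begin{equation}\label{infty}
\beta(x)\to\infty\quad\text{as }x\to D.
\end{equation}

Let $M\to X\setminus D$ be the quasi--\'etale cover given by a torsion free subgroup of finite index in the image of $\rho$. The smooth locus of a klt germ has finite fundamental group \cite{Br}. So $\Phi$ is single valued near every point of $M$, and $d\Phi$ trivializes $T_M$ there. A klt variety with locally free tangent sheaf is smooth (\cite{GKKP}, Theorem~6.1). Hence $M$ is smooth, $\Phi$ extends and is \'etale everywhere, and $M$ inherits a complex hyperbolic metric. This metric is complete by \eqref{infty}, because $\log b$ has bounded gradient on $\BB^n$. So $M$ is a ball quotient. Its volume is finite by the Schwarz lemma, applied on a normal crossing compactification.
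\end{proof}

\section{Abelian fibrations}\label{sec ab}

We begin with a statement about smooth families.

\begin{lemma}\label{killing}
Let $(Z'\times\C^g)/\Lambda\to Z'$ be a family of complex tori over a ball with coordinates $t$, and let $\nabla$ be a holomorphic connection on the tangent bundle of the total space. Then $\nabla$ is preserved by all vector fields $Y_\lambda=\lambda(t)\cdot\partial/\partial z$, $\lambda\in\Lambda\otimes\C$.
\end{lemma}

\begin{proof}
The Lie derivatives of $\nabla$ along the fields $\partial/\partial z_i$ are holomorphic tensors. On a fibre, the tensor bundle has a filtration whose quotients have translation invariant frames. Sections of these quotients are constant, so each further Lie derivative moves a section one step down the filtration. Thus the Christoffel symbols are polynomials in $z$ of bounded degree. The pull--back of $\nabla$ under $z\mapsto z+\lambda(t)$ then depends polynomially on $\lambda\in\Lambda\otimes\C$. It is constant on the Zariski dense subset $\Lambda$, hence constant.
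\end{proof}

\begin{proposition}\label{inter}
Under the hypotheses of Theorem~\ref{min}, assume $0<\kappa(K)<n$. Then $\kappa(K)=1$, and $X\setminus D$ has a quasi--\'etale cover of type 3.
\end{proposition}

\begin{proof}
Let $f:X\to Z$ be the Iitaka fibration, $g$ its relative dimension, and $U=X^\circ\setminus D$. By Lemma~\ref{boundary}, $f(D)$ is finite. The bundle $mK$ is a pull--back from $Z$, and we only use local generators $\sigma$ coming from $Z$. We write $\nabla=\nabla^\sigma$.

A general fibre $F$ is klt with $K_F\equiv0$ and trivial normal bundle. If $g\ge2$, then \eqref{chern}, applied to $V$ on a general surface in $F$, shows that $c_2(F)$ vanishes on that surface. By \cite{LT}, Theorem~1.2, $F$ is the quotient of an abelian variety by a finite group acting freely in codimension one. This also holds for $g=1$. Apply it to the geometric generic fibre and spread out. Then, over a small ball around a general point of $Z$, $X$ has a quasi--\'etale cover as in Lemma~\ref{killing}, to which $\nabla$ extends. The $Y_\lambda$ also preserve $\sigma$, which is a multiple of $(dt\wedge dz)^m$ by a function of $t$.

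Let $\cK$ be the sheaf of vector fields on $U$ which are tangent to the fibres of $f$ and preserve $\sigma$ and $\nabla$. It does not depend on $\sigma$. The first claim is a logarithmic form of Nomizu's extension theorem \cite{No}.

\claim{1}{$\cK$ is a local system. Around $D$ its monodromy is unipotent, and its sections have at most logarithmic growth in a frame of $\cT$.}

\noindent{\em Proof of Claim 1.} A field $Y$ preserves $\nabla$ if and only if $A=\nabla Y$ satisfies $\nabla_vA=\Curv(v,Y)$. So the pairs $(Y,A)$ are the parallel sections of a logarithmic connection on $\cT\oplus{\rm End}\,\cT$, and Lemma~\ref{parallel} applies on $U$. The other two conditions defining $\cK$ persist under analytic continuation. The residue of this connection is
\[
(Y,A)\mapsto\big(RY-A\xi,\ [R,A]-\Curv(\xi,Y)\big).
\]
Filter $\cT|_D$ by giving weight $1$ to $\xi$ and weight $0$ to the quotient, and take the induced filtration on ${\rm End}\,\cT|_D$. By \eqref{res} and \eqref{curv} the residue raises weights, so it is nilpotent. Restriction to discs transversal to $D$ gives Claim~1.

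\medskip
The monodromy group of $\cK$ has a normal subgroup of finite index in which no eigenvalue is a non--trivial root of unity (\cite{Ra}, Theorem~6.11). Replace $X$ by the corresponding cover and $D$ by its reduced preimage. The divisor $K$, the connection and $\cK$ pull back. The cover is klt, because its canonical divisor is the pull--back of some $K_X+\sum(1-1/e_i)D_i$. We no longer need $\Q$--factoriality.

The group $\pi_1(F_{\rm reg})$ is crystallographic, and it acts on the restrictions of the $Y_\lambda$ to the fibre through its finite linear part. By the choice of the cover this part is trivial. Hence $f$ is now smooth with abelian fibres over a dense Zariski open set $Z_0\subset Z$.

Let $\Lambda$ be the pull--back to $U_0=f^{-1}(Z_0)$ of the local system of period lattices. By $\lambda\mapsto Y_\lambda$ it is a subsystem of $\cK$. As $\pi_1(U_0)\to\pi_1(U)$ is onto, $\Lambda$ extends to $U$, with unipotent monodromy around $D$. Let $(\cH,\GM)$ be the canonical extension of $\Lambda\otimes\cO$ to $X^\circ$ and to the charts. The Hodge filtration extends to a subbundle $F^0\subset\cH$ (\cite{Sch}). Put $\fa=\cH/F^0$. A polarization gives $F^0\simeq\fa^*$.

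By Claim~1, $\lambda\mapsto Y_\lambda$ defines a holomorphic map $\cH\to\cT$ on $X^\circ$. It factors through a map $\fa\to\cT$, which over $U_0$ is the inclusion of the relative tangent bundle.

\claim{2}{On a big open subset of $X^\circ$, $\fa$ is a subbundle of $\cT$, and $\fa\otimes L$ has a holomorphic connection.}

\noindent{\em Proof of Claim 2.} We first construct local projections $\cT\to\fa$. The fibration $U_0\to Z_0$ is a torsor under an abelian scheme $\cA_0$. After shrinking $Z_0$, choose an \'etale multisection, of degree $d$ say. Summing the differences between a point and the $d$ points of the multisection in its fibre gives a morphism
\[
\psi:U_0\to\cA_0,\qquad\psi(x+a)=\psi(x)+d\,a.
\]
View $\psi$ as a section of $f^*\cA_0$. The monodromy of $\Lambda$ is trivial or unipotent around every prime divisor of $X$. So $f^*\cA_0$ extends over a big open subset to a semiabelian scheme with Lie algebra $\fa$, the identity component of the N\'eron model. After replacing $\psi$ and $d$ by a common multiple, $\psi$ extends to a section of this scheme over a big open subset.

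Locally write $\psi=\exp(d\,\nu)$ with a holomorphic section $\nu$ of $\fa$. The periods of a semiabelian variety span its Lie algebra. So $\nu$ lifts to a section $\tilde\nu=\sum\nu_i\lambda_i$ of $\cH$, where the $\nu_i$ are holomorphic and the $\lambda_i\in\Lambda$ are invariant under the local monodromy. Put
\[
p=\GM\tilde\nu\bmod F^0\ \in\ \Omega^1_X\otimes\fa.
\]
This form has no pole, so $p(\xi)=0$ along $D$. On a fibre over $Z_0$, $\nu$ is the linear coordinate up to a constant. Hence $p:\cT\to\fa$ is a left inverse of $\fa\to\cT$. So $\fa$ is a subbundle, and $p$ is a projection onto it.

For a section $h$ of $\cH$ with class $a\in\fa$, define $A_h\in{\rm End}\,\cT$ by
\[
A_h(v)=\nabla_va-(\GM_vh\bmod F^0).
\]
This is $\cO$--linear in $h$, and $A_\lambda=\nabla Y_\lambda$ for flat $\lambda$. If $\mu$ is a section of $F^0$, then $A_\mu=-\GM\mu\bmod F^0$. It maps $\cT$ to $\fa$, and it annihilates $\fa$ because $F^0$ is constant along the fibres. Moreover,
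\begin{equation}\label{commute}
[A_\mu,A_h]=0\qquad(\mu\in F^0,\ h\in\cH).
\end{equation}
To check this at $x\in U_0$, extend $\mu(x)$ and $h(x)$ to flat sections $\mu_0$ and $\lambda$. The field $Y_{\mu_0}$ preserves $\nabla$ and commutes with $Y_\lambda$, so it preserves the tensor $\nabla Y_\lambda$. It vanishes at $x$, so its linear part $A_\mu(x)$ commutes with $A_\lambda(x)$.

Now define
\begin{equation}\label{newconn}
\nabla'_va=p\big(\nabla_va-A_h(pv)\big)=(\GM_vh\bmod F^0)+pA_h(1-p)v.
\end{equation}
The first expression does not depend on the lift $h$ of $a$, and defines a logarithmic connection on $\fa$. Its residue vanishes, by \eqref{res} and $p(\xi)=0$. So $\nabla'$ is holomorphic.

Another choice of $\tilde\nu$ differs from the given one by a flat section and a section $\mu$ of $F^0$. It replaces $p$ by
\[
p-A_\mu=(1+A_\mu)\,p\,(1+A_\mu)^{-1}.
\]
By \eqref{commute}, $pA_h(1-p)$ is then replaced by its conjugate under $1+A_\mu$. Its products with $A_\mu$ on either side are zero, so it does not change. By the second expression in \eqref{newconn}, $\nabla'$ is independent of $\tilde\nu$.

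Finally, a change of $\sigma$ changes $\nabla$ by a form \eqref{sigma} which vanishes on $\fa$. This adds $\varphi(v)a$ to $A_h(v)$ and to $\nabla'_va$. Thus the $\nabla'$ glue to a connection on $\fa\otimes L$, and Claim~2 follows.

\claim{3}{$Z$ is a curve. Each fibre of $f$ is either contained in $D$, or it is disjoint from $D$ and all its components have the same multiplicity.}

\noindent{\em Proof of Claim 3.} The connection of Claim~2 extends to the charts. On a general surface $S$, \eqref{chern} for $\fa\otimes L$ gives
\begin{equation}\label{classes}
c_1(\fa)=-gL,\qquad \ch_2(\fa)=\tfrac g2L^2.
\end{equation}
For $\cH$, an extension of $\fa$ by $\fa^*$, it gives $\ch_2(\fa)=0$. Hence $K^2\cdot S=0$. So $Z$ is a curve and $g=n-1$.

The sheaf $N=(\cT/\fa)^*$ is the saturation of $f^*K_Z$ in $\Omega^1_X(\log D)$. Let $P$ run through the components of the fibres, with multiplicities $m_P$. Then
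\[
N=f^*K_Z+\sum c_PP,\qquad c_P=\begin{cases}m_P&\text{if }P\subset D,\\ m_P-1&\text{otherwise.}\end{cases}
\]
On $S$ we have $N\equiv K-gL=2L$ by \eqref{classes}, and this class comes from $Z$. By Zariski's lemma on $S$, the ratio $c_P/m_P$ is constant on each fibre. This proves Claim~3.

\medskip
Let $m_z$ be the multiplicity of the fibre over $z\notin f(D)$, and put $\Delta=f(D)+\sum(1-1/m_z)z$. On $S$ we have
\begin{equation}\label{base}
f^*(K_Z+\Delta)\equiv2L.
\end{equation}
So $(Z,\Delta)$ is a hyperbolic orbifold. It has a finite cover $\bar C\to Z$ with ramification index exactly $m_z$ over each $z\notin f(D)$, and with sufficiently divisible indices over $f(D)$. Let $\Sigma\subset\bar C$ be the preimage of $f(D)$, let $C=\bar C\setminus\Sigma$, and let $M$ be the normalization of $X\times_ZC$. Then $M$ is a quasi--\'etale cover of $X\setminus D$, and $M\to C$ is proper with generically reduced fibres.

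The monodromy of the periods around a point of $C$ equals that of $\Lambda$ around a component of its fibre, so it is trivial. Hence $\cA_0$ extends to an abelian scheme $\cA\to C$, with unipotent monodromy around $\Sigma$. By \ref{notation}(b), $\psi$ extends to a proper morphism $M\to\cA$. On a big open subset of $M$ the map to $C$ is smooth with relative tangent bundle $\fa$, on which the differential of $\psi$ is multiplication by $d$. So $\psi$ is \'etale in codimension one. By purity of the branch locus, the finite part of its Stein factorization is \'etale. The birational part contracts no divisor and has smooth target, so it is an isomorphism.

Thus $M\to\cA$ is finite \'etale. After base change to a component of $\psi^{-1}(0)$, which is \'etale over $C$, $M$ becomes an abelian scheme. Its Hodge bundle pulls back to $\fa^*$, so \eqref{classes} and \eqref{base} give \eqref{arakelov}.
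\end{proof}

\section{The classification}\label{sec main}

\begin{theorem}\label{main}
A pair $(X,D)$ admits a holomorphic projective connection if and only if $X\setminus D$ has a quasi--\'etale cover which is
\begin{enumerate}
\item $\PP_n$,
\item a principal $(\C^*)^k$--bundle over an abelian variety, $0\le k\le n$,
\item a Kuga family, or
\item a smooth quotient of $\BB^n$ of finite volume,
\end{enumerate}
and, in the last three cases, $K_X+D$ is nef. Each of these pairs admits a flat holomorphic projective connection.
\end{theorem}

\begin{proof}
The conditions are necessary by Proposition~\ref{nec} and sufficient by Proposition~\ref{suff}. The connection obtained there is flat in type 2. In the other types $K\not\equiv0$, and Theorem~\ref{flat} applies.
\end{proof}

\begin{proposition}\label{nec}
A pair with a holomorphic projective connection satisfies the conditions of Theorem~\ref{main}.
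\end{proposition}

\begin{proof}
We first reduce to the $\Q$--factorial case. By \cite{BCHM} there is a small $\Q$--factorialization $Y\to X$ with $K_Y$ nef over $X$. Let $D_Y$ be the strict transform of $D$. Then $-D_Y$ is nef over $X$, so $D_Y$ is the full preimage of $D$. Suppose that $M\to Y\setminus D_Y$ is a cover as in the theorem, and let $M\to M_0\to X\setminus D$ be the Stein factorization. Then $M_0$ is quasi--\'etale over $X\setminus D$, hence klt. The birational morphism $M\to M_0$ is an isomorphism: this is clear for $\PP_n$, and otherwise \ref{notation}(b) applies to its inverse.

So let $X$ be $\Q$--factorial, and run the program of \ref{notation}(a). No step extracts a divisor, so the connection passes to every model. By Lemma~\ref{boundary} a contracted curve does not lie in the boundary, and so it has non--negative intersection with it. Hence every step is also $K_X$--negative, and by induction every model is klt. By Theorems~\ref{mfs} and \ref{min}, it suffices to show that there is no step at all.

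Suppose that $(X_-,D_-)\dashrightarrow(X_+,D_+)$ is the last step, and write $K_\pm$ for the log canonical divisors. Let $M\to X_+\setminus D_+$ be a cover from the list, and let $M_-$ be the normalization of $X_-\setminus D_-$ in the function field of $M$.

{\em Case 1: the step is a contraction $\pi$ of a divisor $P$.} Then $K_-=\pi^*K_++aP$ with $a>0$, and $P\not\subset D_-$. Lemma~\ref{boundary} on both sides shows that $P$ is numerically trivial on $D_-$, so $P\cap D_-=\emptyset$. Therefore $M_-$ maps to $M$. Apply Lemma~\ref{ram} to $M_-\to X_-$ and $M_-\to M$ at a general point of a divisor over $P$. The ramification divisors differ by the pull--back of $aP$. Hence $a=0$, a contradiction.

{\em Case 2: the step is a flip.} If $D_-$ were positive on the flipping curves, then $D_+$ would be negative on the flipped curves and would contain them. This is excluded by Lemma~\ref{boundary}, since $K_+$ is positive on them. So the flip takes place away from the boundaries. In particular $M_-\dashrightarrow M$ is an isomorphism in codimension one, with graph proper over both sides, and $M_-$ is klt. The Picard number of $X_+$ is at least two, so $M\ne\PP_n$ and $K_+$ is nef. By \ref{notation}(b), $M_-\to M$ is a morphism. Then $K_{M_-}$ is the pull--back of $K_+$. But it is negative on the preimage of a flipping curve, a contradiction.
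\end{proof}

\begin{proposition}\label{suff}
A pair satisfying the conditions of Theorem~\ref{main} has a holomorphic projective connection. In type 2 it has a flat one.
\end{proposition}

\begin{proof}
Let $M\to X\setminus D$ be the given cover. Its Galois closure is \'etale over $M$ by purity. If $M=\PP_n$, then $X$ is a quotient of $\PP_n$ by projective transformations, and we are done.

Otherwise we may assume that $M$ has a good compactification $(\bar M,\partial)$. Let $X'$ be the normalization of $X$ in the function field of $M$, and let $D'=X'\setminus M$. Then $(X',D')$ is log canonical, and $K_{X'}+D'$ is the pull--back of $K$, hence nef. By the negativity lemma,
\begin{equation}\label{crepant}
K_{X'}+D'\ \text{ and }\ K_{\bar M}+\partial\ \text{ have the same pull--back to a common resolution.}
\end{equation}
So at a general point of each component of $D'$, the map $X'\dashrightarrow\bar M$ has invertible logarithmic Jacobian, and the local holomorphic connections on $T_{\bar M}(-\log\partial)$ pull back to $T_{X'}(-\log D')$. This gives a holomorphic projective connection on $(X',D')$. By \ref{norm} we may pull it back to the Galois closure, average it, and descend it to $(X,D)$.

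In type 2 we may take $M$ itself Galois over $X\setminus D$. No averaging is needed then, because every algebraic automorphism of $M$ preserves the affine structure. Indeed, it lifts to $(z,w)\mapsto(\alpha z+z_0,\ \beta w+h(z))$ with $\alpha$ and $\beta$ linear. Since the lift normalizes the maps \eqref{AH},
\[
h(z+\lambda)-h(z)=H(\alpha z,\alpha\lambda)-\beta H(z,\lambda)+c(\lambda).
\]
So $h''$ is periodic, hence constant, and $h''(z,\lambda)=H(\alpha z,\alpha\lambda)-\beta H(z,\lambda)$. The left side is linear in $\lambda$ and the right side is antilinear. Hence $h''=0$.
\end{proof}

It remains to prove flatness. For compact Kuga threefolds it is due to Biswas and Dumitrescu \cite{BD}. The uniqueness of the flat structure on a compact ball quotient goes back to Mok and Yeung \cite{MY}. The integration along discs below is in the spirit of Mok's work on metric rigidity.

\begin{theorem}\label{flat}
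If $K_X+D\not\equiv0$, then every holomorphic projective connection on $(X,D)$ is flat.
\end{theorem}

\begin{proof}
By Proposition~\ref{nec}, $X\setminus D$ has a cover $M$ from the list, and by \eqref{crepant} it is not of type 2. On $\PP_n$ the connection is unique, since $H^0(S^2\Omega^1\otimes T)=0$.

Let $M$ be of type 3. On $\HH\times\C^g$, the geodesics transversal to the fibres are the solutions of an equation $z''=\Psi(\tau,z,z')$. By Lemma~\ref{killing} this equation is invariant under all maps $z\mapsto z+\lambda\tau+\mu$, so $\Psi$ depends on $\tau$ only. Subtracting one solution from $z$ turns the geodesics into lines. Hence the connection is flat.

Let $M=\BB^n/\Gamma$ be of type 4, with good compactification $(\bar M,\partial)$. The normalized representatives of the given connection and of the standard one differ by a trace free tensor $\Theta\in H^0(M,S^2\Omega^1\otimes T)$. We show $\Theta=0$.

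The components of $\partial$ are the only divisors of log discrepancy zero for $(\bar M,\partial)$, and there is one for each end of $M$. By \eqref{crepant} they all appear on $X'$. So $\Theta$ is holomorphic in a frame of $T_{\bar M}(-\log\partial)$. In a cusp, with $z$ bounded, the fields $\partial/\partial z_i$ and $\partial/\partial w$ have lengths of order $b^{-1/2}$ and $b^{-1}$, and we get $|\Theta|=O(b^{3/2})$. The region $b>t$ has volume $O(t^{-n})$. Hence $|\Theta|$ is integrable.

Let $e=(e_0,\dots,e_n)$ be a unimodular frame of $\C^{n+1}$ with $[e_0]\in\BB^n$. The maps $v_i:e_0\mapsto e_i$, $1\le i\le n$, form a basis of the tangent space at $[e_0]$. Let $s(e)$ be the coefficient of $v_n$ in $\Theta(v_1,v_1)$. The function $s$ is holomorphic. It does not change if multiples of $e_j$ are added to $e_i$ for $j<i$, and $e_i\mapsto t_ie_i$ multiplies it by $t_1^2/t_0t_n$. So on an orbit of the group ${\rm SL}_2$ acting on $(e_0,e_n)$, $s$ depends only on $[e_0]$. For $e\in{\rm SU}(1,n)$ it thus defines a holomorphic function on a disc centred at $[e_0]$.

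By the submean inequality, $|s(e)|$ is at most the average of $|s|$ over a circle of fixed radius in this disc. That average is an average of right translates of the integrable function $|s|$ on $\Gamma\backslash{\rm PU}(1,n)$, so both sides have the same integral. Equality therefore holds everywhere, and $s$ is constant on each disc. This means that the infinitesimal transformation $e_0\mapsto e_n$ annihilates $s$ on ${\rm SU}(1,n)$, hence everywhere. Together with the strictly triangular transformations above, it generates $\mathfrak{sl}_{n+1}$. So $s$ is constant, and it is zero because its character is non--trivial.

Consequently $\Theta(v,v)\in\C v$ for all $v$. Being trace free, $\Theta$ vanishes.
\end{proof}

\begin{remark}\label{lc}
The klt type hypothesis cannot be dropped from Theorem~\ref{main}, even for $n=3$ and $D=0$. Let $X\subset\PP_5$ be given by $P(x_0,x_1,x_2)=Q(x_3,x_4,x_5)=0$, where $P$ and $Q$ define smooth plane cubics. Then $X$ is log canonical, with two curves of simple elliptic singularities. Its smooth locus is a $\C^*$--bundle over the product of the two cubics, so it has a flat affine connection. Since $X$ is not klt, it has no smooth quasi--\'etale cover. The Baily--Borel compactifications of non--compact smooth ball quotients give further examples.
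\end{remark}

\end{document}
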